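\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\title{Masas whose intermediate subfactors have no new central sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\maketitle

\begin{abstract}\noindent In \cite{Po83} Sorin Popa used central sequences to prove that every subfactor of a free group factor containing the generator masa is full. We show that a phenomenon of this kind occurs in all separable II$_1$ factors: \emph{every separable II$_1$ factor $\cM$ has a masa $\cA$ such that $\cP'\cap\cM^\omega=\cM'\cap\cM^\omega$ for all subfactors $\cA\subseteq\cP\subseteq\cM$.} If $\cM$ is full, then $\cA$ is maximal among subalgebras with property Gamma, and it can be replaced by any separable diffuse amenable tracial algebra. If $\cM$ has property Gamma, for instance if it is hyperfinite, then every algebra between $\cA$ and $\cM$ is a direct sum of corners of $\cA$ and of $\cM$.
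\end{abstract}

\section{Introduction}
The central sequence algebra $\cM'\cap\cM^\omega$ is one of the oldest invariants of a II$_1$ factor $\cM$. It is nontrivial exactly when $\cM$ has property Gamma \cite{MvN43}, and noncommutative exactly when $\cM$ absorbs the hyperfinite factor $\cR$ \cite{MD70}. Its triviality is equivalent to a spectral gap \cite{Co76}. It also detects the position of subalgebras: answering a question from \cite{Po83}, I.~Chifan and S.~Das showed that no proper irreducible subfactor of $\cR$ contains $\cR'\cap\cR^\omega$ in its ultrapower \cite{CD18}.
\vskip 0.04in
\noindent That question came from the study of maximal amenability. R.V.~Kadison had asked whether every self-adjoint element of a II$_1$ factor lies in a hyperfinite subfactor \cite{Ka67}. S.~Popa found a counterexample by analyzing the sequences that asymptotically commute with the generator masa $\cA\subseteq L(\mathbb F_n)$. He proved that any intermediate von Neumann algebra is the direct sum of a corner of $\cA$ and of full factors \cite[Section 3]{Po83}. He also expected every diffuse amenable algebra to occur as a maximal amenable subalgebra of every non-amenable separable II$_1$ factor; see \cite[Section 1]{Sh06}, and \cite[Section 6]{Fa07} where the abelian case is listed as open. Maximal amenable subalgebras were later found in free products and tensor products of free group factors \cite{Ge96,Sh06}, and in factors of hyperbolic groups and lattices \cite{BC15,ACFI26}. Popa's stronger conclusion, maximality with respect to property Gamma, was extended to free products by C.~Houdayer \cite{Ho15}. All these results use a concrete model of the ambient factor. This leaves the following question: \textit{Does every separable II$_1$ factor contain a masa whose intermediate subfactors have only the central sequences of the ambient factor?}
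\vskip 0.04in
\noindent We prove that it does (Theorem \ref{main}), and we describe the non-factorial intermediate algebras as well. For a \emph{full} factor, Popa's structure theorem holds word for word, and it holds for a generic embedding of any separable diffuse amenable algebra (Theorem \ref{fullthm}). In a factor with \emph{property Gamma} we construct a masa $\cA$ whose only intermediate algebras are the unavoidable ones, $\cA z_0\oplus\bigoplus_{n\geq1}z_n\cM z_n$ (Theorem \ref{gammathm}). Consequently hyperfiniteness, property Gamma and the McDuff property are each characterized by the corresponding version of Kadison's question, and every non-amenable separable II$_1$ factor has a maximal amenable masa (Corollary \ref{cor}). In the Gamma case we treat only masas, and in neither case do we claim the asymptotic orthogonality property of \cite{Po83}.
\vskip 0.04in
\noindent The proof turns almost commuting projections to our advantage. If $x$ commutes with a fine partition of unity, we place this partition on the left of $x$ and a carefully chosen second partition on its right. Together they force any vector that is central for both, and correlated with $x$, to almost commute with a prescribed finite set. The main point is that the number of projections needed does not depend on the factor or on the finite set (Proposition \ref{pair}).
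\vskip 0.04in
\noindent Several ingredients have earlier sources. Proposition \ref{gap} is a reformulation of the recent theorem that fullness passes to ultraproducts \cite{Fu26}. The idea in Lemma \ref{pack} of separating the block positions occupied by different operators is taken from that paper, and is related to the thinness of Gamma factors \cite{GP98}. We give full proofs because we need a version for arbitrary bimodules. The construction in Proposition \ref{pair} is inspired by the zig-zag product \cite{RVW02}, and the iteration in Proposition \ref{kill} by the weak regularity lemma \cite{FK99}. The inductive control of densities in Theorem \ref{gammathm} follows Popa's construction of coarse subalgebras \cite{Po21}.

\section{Proof of the Main Result}

\noindent{\large\bf Bimodules and partitions}. We fix a free ultrafilter $\omega$ on $\mathbb N$. Subalgebras are unital von Neumann subalgebras, and a II$_1$ factor is called \emph{full} if it does not have property Gamma. Both fullness and property Gamma pass to corners. A \emph{partition} is a finite dimensional abelian subalgebra, and its minimal projections are its \emph{atoms}. It is \emph{uniform} if all atoms have the same trace.
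\vskip 0.04in
\noindent Let $\cH$ be a Hilbert $\cM$-bimodule and $\cB\subseteq\cM$ a finite dimensional subalgebra. Then $\Pi_\cB\xi=\int_{\mathcal U(\cB)}u\xi u^*\,du$ is the orthogonal projection onto the $\cB$-central vectors. On $\cM$ it agrees with $E_{\cB'\cap\cM}$. A vector $\xi$ is \emph{subtracial} if $\|x\xi\|\leq\|x\|_2$ and $\|\xi x\|\leq\|x\|_2$ for all $x\in\cM$. Subtracial vectors form a closed convex set which is stable under left and right multiplication by contractions. Any two of them satisfy $|\langle x\xi,\eta\rangle|\leq\|x\|_1$. In $L^2(\cM)$ they are the contractions of $\cM$. For a subalgebra $\cP$, the Jones projection $e_\cP\in L^2(\langle\cM,e_\cP\rangle)$ is subtracial and $\cP$-central, and $\langle xe_\cP x^*,e_\cP\rangle=\|E_\cP(x)\|_2^2$.
\vskip 0.04in
\noindent We will use the following known results.

\begin{thm}\label{known} Let $\cN$ be a II$_1$ factor.
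\begin{enumerate}[i)]
\item \cite{Di69,Co76} If $\cN$ has property Gamma, then every finite subset almost commutes in $\|\cdot\|_2$ with a symmetry of trace zero. If $\cN$ is also separable, then $\cN'\cap\cN^\omega$ is diffuse.
\item \cite[Theorem 2.1]{Co76} If $\cN$ is full (not necessarily separable) and $\eps>0$, there are unitaries $u_1,\dots,u_r\in\cN$ with $\|\frac1r\sum_su_sxu_s^*-\tau(x)\|_2\leq\eps\|x\|_2$ for all $x\in\cN$.
\item \cite{Po95} For every separable subalgebra of $\cN^\omega$ there is a Haar unitary in $\cN^\omega$ that is free from it.
\item \cite[Lemma 2.7]{Io15} If $\cN$ is separable and $\cP\subseteq\cN$ is a subalgebra, there is a projection $z\in\cZ(\cP'\cap\cN)\cap\cZ(\cP'\cap\cN^\omega)$ such that $(\cP'\cap\cN^\omega)z$ is diffuse, while $(\cP'\cap\cN^\omega)(1-z)=(\cP'\cap\cN)(1-z)$ is atomic.
\item \cite{Ha07,Pi14} There is an integer $d_0$ such that every $M_k(\mathbb C)$ contains unitaries $a_1,\dots,a_{d_0}$ with $\|\frac1{d_0}\sum_sa_sxa_s^*\|_2\leq\frac12\|x\|_2$ for all $x$ of trace zero.
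\end{enumerate}
\end{thm}

\noindent Part ii) is obtained from Connes' spectral gap by taking a power of a lazy random walk. If $\cB\subseteq\cN$ is a matrix subalgebra, every $\cN$-bimodule has the form $L^2(\cB)\otimes\cH_0$. So the unitaries $a_s\in\cB$ given by v) satisfy, for all vectors $\xi$,
\begin{equation}\label{exp}\|\xi-\Pi_\cB\xi\|\leq2\max_s\|[a_s,\xi]\|.\end{equation}

\noindent For a partition $\cA\subseteq\cM$ and $x\in\cM$ put
\[\phi_\cA(x)=\sum_{e,f}\frac{\|exf\|_2^2}{\tau(e)\tau(f)}\,e\otimes f,\]
where $e,f$ run over the atoms. This is the density of the functional $a\otimes b\mapsto\langle axb,x\rangle$ on $\cA\otimes\cA$ with respect to $\tau\otimes\tau$.

\begin{lem}\label{split} Let $\cA$ be a partition in a II$_1$ factor $\cM$, $e$ an atom, $F\subset\cM$ finite, $k\geq1$ and $\eps>0$. One can split $e$ into projections $f_1,\dots,f_k$ of equal trace so that the new partition $\cA_1$ satisfies, for all $x\in F$:
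\begin{enumerate}[i)]
\item $\sum_i\|f_ixf_i-\frac{\tau(ex)}{\tau(e)}f_i\|_2^2\leq\frac1k\|exe\|_2^2+\eps$;
\item if $exe=0$, then $\|\phi_{\cA_1}(x)-\phi_\cA(x)\|_1\leq\eps$.
\end{enumerate}
\end{lem}
\begin{proof} By Theorem \ref{known} iii), choose the $f_i$ in $(e\cM e)^\omega$, free from the elements $exe$, $exfx^*e$, $ex^*fxe$, where $x\in F$ and $f$ is an atom. Freeness gives $\|f_iyf_i\|_2^2=k^{-2}\|y\|_2^2$ for $y=exe-\frac{\tau(ex)}{\tau(e)}e$. For $f\neq e$ it gives $\|f_ixf\|_2^2=\frac1k\|exf\|_2^2$ and $\|fxf_i\|_2^2=\frac1k\|fxe\|_2^2$. Now lift the $f_i$ to sequences of partitions of $e$ and take a suitable term.\end{proof}

\vskip 0.04in
\noindent{\large\bf Two partitions in general position}. Put $d=d_0+2$. We say that a II$_1$ factor has property $(\Gamma_\delta)$ if for any $d$ unitaries $u_j$ there is a symmetry $t$ of trace zero with $\|[u_j,t]\|_2\leq\delta$ for all $j$. The next lemma shows that under this assumption $d$ unitaries can stand in for any finite family.

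\begin{lem}\label{pack} Let $0<\delta\leq1$, let $\cN$ have property $(\Gamma_\delta)$, and let $w_1,\dots,w_n\in\cN$ be contractions. There are unitaries $y_1,\dots,y_d\in\cN$ such that every subtracial vector $\xi$ in every $\cN$-bimodule satisfies
\[D(\xi):=\Big(\frac1n\sum_i\|[w_i,\xi]\|^2\Big)^{1/2}\leq9\delta^{-1/2}\max_j\|[y_j,\xi]\|+39\delta^{1/2}.\]
\end{lem}
\begin{proof} We first show that for every matrix subalgebra $\cB$ and every contraction $w$ there is a trace zero symmetry $t\in\cB'\cap\cN$ with $\|[w,t]\|_2\leq7\delta$. Since $w$ is an average of two unitaries, $(\Gamma_\delta)$ and (\ref{exp}) give a trace zero symmetry $t_0$ with $\|[w,t_0]\|_2\leq\delta$ and $\|t_0-b\|_2\leq2\delta$, where $b=\Pi_\cB t_0$. Maximize $\tau(tb)$ over the self-adjoint contractions $t\in\cB'\cap\cN$ of trace zero. The maximum is at least $\|b\|_2^2$, and it is attained at an extreme point, which is a symmetry. Then $\|t-t_0\|_2^2\leq2-2\|b\|_2^2=2\|t_0-b\|_2^2\leq8\delta^2$, which proves the claim.
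\vskip 0.04in
\noindent Fix an integer $L\geq4n\delta^{-2}$ and use the claim $L$ times for each $w_i$. Each time, complete the new symmetry to a copy of $M_2(\mathbb C)$ commuting with the previous copies. We obtain $\cB\cong M_2(\mathbb C)^{\otimes nL}$ whose diagonal symmetries $t_{i,r}$ satisfy $\|[w_i,t_{i,r}]\|_2\leq7\delta$ for $i\leq n$, $r\leq L$.
\vskip 0.04in
\noindent Let $G=(\mathbb Z/2)^{nL}$. Every $\cN$-bimodule is the orthogonal sum, over $g\in G$, of the spaces of vectors of \emph{degree} $g$, on which $\Ad t_{i,r}=(-1)^{g_{i,r}}$. Write $w_i=\sum_gw_i(g)$ accordingly. Let $\Sigma_i$ be the set of $g$ for which at most $L/4$ of the coordinates $g_{i,1},\dots,g_{i,L}$ are nonzero. We have $\|[w_i,t_{i,r}]\|_2^2=4\sum_{g_{i,r}=1}\|w_i(g)\|_2^2$. Hence the inequalities of Markov and Chebyshev give
\[\sum_{g\notin\Sigma_i}\|w_i(g)\|_2^2\leq49\delta^2,\qquad|\Sigma_i|\leq\frac4L|G|.\]
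Choose $h_1,\dots,h_n\in G$ independently and uniformly. Let $s_i$ be the sum of the $w_i(g)$ over those $g\in\Sigma_i$ for which $g+h_i\notin\bigcup_{j\neq i}(\Sigma_j+h_j)$. The expectation of $\|w_i-s_i\|_2^2$ is at most $49\delta^2+4n/L$, so we can fix the $h_i$ with $\frac1n\sum_i\|w_i-s_i\|_2^2\leq50\delta^2$. Let $\sigma_i\in\cB$ be a unitary of degree $h_i$. The elements $\sigma_is_i$ then involve disjoint sets of degrees. Put
\[y=n^{-1/2}\sum_i\lambda_i\sigma_iw_i,\qquad s=n^{-1/2}\sum_i\lambda_i\sigma_is_i.\]
For independent uniform $\lambda_i\in\mathbb T$ we have $\mathbb E\|y-s\|_2^2\leq50\delta^2$ and $\mathbb E\|y\|_4^4\leq2$. So we can fix the $\lambda_i$ with $\|y-s\|_2\leq10\delta$ and $\|y\|_4^2\leq2$. The contraction $y_0=\delta^{1/2}y\,1_{[0,\delta^{-1/2}]}(|y|)$ then satisfies $\|y-\delta^{-1/2}y_0\|_2\leq2\delta^{1/2}$.
\vskip 0.04in
\noindent If $\xi'$ is subtracial and $\cB$-central, the vectors $[\sigma_is_i,\xi']=\sigma_i[s_i,\xi']$ involve disjoint sets of degrees. Thus $\|[s,\xi']\|^2=\frac1n\sum_i\|[s_i,\xi']\|^2$, and
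\[D(\xi')\leq\|[s,\xi']\|+15\delta\leq\|[y,\xi']\|+35\delta\leq\delta^{-1/2}\|[y_0,\xi']\|+39\delta^{1/2}.\]
Let $y_1,\dots,y_d$ consist of the unitaries in (\ref{exp}) and two unitaries with average $y_0$. Given $\xi$, put $\eta=\max_j\|[y_j,\xi]\|$ and $\xi'=\Pi_\cB\xi$. Then $\|\xi-\xi'\|\leq2\eta$. So $\|[y_0,\xi']\|\leq5\eta$ and $D(\xi)\leq D(\xi')+4\eta$, and the lemma follows.\end{proof}

\begin{prop}[cf.\ \cite{Fu26}]\label{gap} For every $\eps>0$ there is an integer $r$ such that every full II$_1$ factor contains unitaries $u_1,\dots,u_r$ with $\|\frac1r\sum_su_sxu_s^*-\tau(x)\|_2\leq\eps$ for all contractions $x$.\end{prop}
\begin{proof} Let $\delta=1/2500$. In a full factor take unitaries $w_i$ as in Theorem \ref{known} ii) with constant $1/2$. Then $D(t)\geq1$ for every symmetry $t$ of trace zero. If the factor had property $(\Gamma_\delta)$, Lemma \ref{pack} would give such a $t$ with $D(t)\leq48\delta^{1/2}<1$. So every full factor contains $d$ unitaries witnessing the failure of $(\Gamma_\delta)$. By Theorem \ref{known} i), every ultraproduct of full factors is therefore full.
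\vskip 0.04in
\noindent Suppose that the conclusion fails for $r=k!$ in a full factor $\cN_k$, for each $k$. Apply Theorem \ref{known} ii) to $\prod_\omega\cN_k$ with constant $\eps/2$, and lift the unitaries. For $\omega$-almost all $k$ the lifts satisfy the required inequality, since otherwise the offending contractions would give one in the ultraproduct. Repeating the lifted unitaries equally often gives a contradiction for large $k$.\end{proof}

\begin{prop}\label{pair} For every $\eps>0$ there are integers $m_1,m_2$ with the following properties. Let $\cN$ be a II$_1$ factor and $\cD\subseteq\cN$ a uniform partition with $m$ atoms.
\begin{enumerate}[i)]
\item If $\cN$ is full and $m=m_1$, there is a partition $\cG$ such that $\|\Pi_\cD x-\tau(x)\|_2\leq\eps$ for all contractions $x\in\cG'\cap\cN$.
\item If $\cN$ has property Gamma, $m=m_2$, and $w_1,\dots,w_n\in\cD'\cap\cN$ are contractions, there is a uniform partition $\cG$ with $m$ atoms such that $\Pi_\cD g=1/m$ for every atom $g$ of $\cG$, and
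\[\frac1n\sum_i\|[w_i,\Pi_\cD\xi]\|^2\leq\eps^2\]
for every subtracial $\cG$-central vector $\xi$ in every $\cN$-bimodule.
\end{enumerate}
\end{prop}
\begin{proof} Both parts use the same construction. Fix integers $l,r$, and let $I=\{1,\dots,l\}$, $J=\{1,\dots,r\}^I$ and $m=lr^l$. Denote by $\Delta_I\subseteq M_I(\mathbb C)$ the diagonal, with atoms $e_i$, and by $\hat\Delta_I$ its conjugate under a Fourier matrix. Then $\Pi_{\Delta_I}$ is the trace on $\hat\Delta_I$, and conversely. We use the same notation for $J$. Write $\cN=M_I(\mathbb C)\otimes M_J(\mathbb C)\otimes\cN_0$ in such a way that $\cD=\hat\Delta_I\otimes\Delta_J$. Given unitaries $u_1,\dots,u_r\in\cN_0$, put
\[T=\frac1r\sum_s\Ad u_s,\qquad V=\sum_{i\in I,\,j\in J}e_i\otimes e_j\otimes u_{j(i)},\qquad\cG=V(\Delta_I\otimes\hat\Delta_J)V^*.\]
Every $\cN$-bimodule has the form $M_I(\mathbb C)\otimes M_J(\mathbb C)\otimes\cH_0$ for an $\cN_0$-bimodule $\cH_0$. If $\xi$ is subtracial and $\cG$-central, then $\Pi_{\Delta_J}(V^*\xi V)=\sum_ie_i\otimes1\otimes\xi_i$ with subtracial $\xi_i\in\cH_0$. As $V$ commutes with $\Delta_J$, we get
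\begin{equation}\label{formula}\Pi_\cD\xi=\sum_{j\in J}1\otimes e_j\otimes\frac1l\sum_{i\in I}u_{j(i)}\xi_iu_{j(i)}^*.\end{equation}
For a uniformly random $j$, the vectors $u_{j(i)}\xi_iu_{j(i)}^*$ are independent, have norm at most one, and have means $T\xi_i$. Hence the subtracial vector $\bar\xi=\frac1l\sum_i\xi_i$ satisfies
\begin{equation}\label{zig}\|\Pi_\cD\xi-1\otimes1\otimes T\bar\xi\|\leq l^{-1/2}.\end{equation}
Formula (\ref{formula}), applied in $L^2(\cN)$, also shows that $\Pi_\cD g=1/m$ for each atom $g$ of $\cG$.
\vskip 0.04in
\noindent For i), take $l\geq4\eps^{-2}$, and take $r$ and $u_s\in\cN_0$ from Proposition \ref{gap} with constant $\eps/2$. If $\xi=x$ is a contraction, then $\bar\xi$ is a contraction of trace $\tau(x)$, and (\ref{zig}) gives the result.
\vskip 0.04in
\noindent For ii), choose $l$, $\delta$ and $L$, depending only on $\eps$, so that
\[2l^{-1/2}+9\delta^{-1/2}(2d/L)^{1/2}+39\delta^{1/2}\leq\eps,\]
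and let $r=(4d)^L$. Write $w_i=\sum_zz\otimes w_{i,z}$, where $z$ runs over the atoms of $\cD$. The factor $\cN_0$ has property $(\Gamma_\delta)$, so Lemma \ref{pack} applies to the $nm$ contractions $w_{i,z}$ and gives unitaries $y_1,\dots,y_d\in\cN_0$. The operator $S=\frac1{4d}\sum_j(2+\Ad y_j+\Ad y_j^*)$ satisfies $0\leq S\leq1$. Its power $S^L$ is an average of $r$ inner automorphisms, and we choose the $u_s$ so that $T=S^L$. For $\eta=T\bar\xi$ we have
\[\sum_j\|[y_j,\eta]\|^2=4d\,\langle(1-S)S^{2L}\bar\xi,\bar\xi\rangle\leq2d/L.\]
Since $\|[w_i,1\otimes1\otimes\eta]\|^2=\frac1m\sum_z\|[w_{i,z},\eta]\|^2$, the result follows from Lemma \ref{pack} and (\ref{zig}).\end{proof}

\vskip 0.04in
\noindent{\large\bf Full factors}. For a unitary $u\in\cM^\omega$ let $E_u$ be the conditional expectation onto $\{u\}'\cap\cM^\omega$. It is the pointwise $\|\cdot\|_2$-limit of $\frac1n\sum_{k=1}^n\Ad u^k$. For a finite dimensional subalgebra $\cB\subseteq\cM$ and $x\in\cM$ define
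\[\gamma_\cB(x)=\sup\{\|E_u(x)\|_2:\ u\in\cB'\cap\cM^\omega\text{ is a Haar unitary}\}.\]
This is a seminorm dominated by $\|\cdot\|_2$, and it decreases when $\cB$ increases. By a \emph{refinement} of $\cB$ we mean an algebra generated by $\cB$ and a partition in $\cB'\cap\cM$. A refinement of a refinement is again a refinement, and central projections of $\cB$ remain central in it.

\begin{prop}\label{kill} Let $\cM$ be a full II$_1$ factor, $\cB\subseteq\cM$ a finite dimensional subalgebra, $x\in\cM$ and $\eps>0$. Then $\cB$ has a refinement $\tilde\cB$ with $\gamma_{\tilde\cB}(x-E_{\tilde\cB}(x))<\eps$.\end{prop}
\begin{proof} For a minimal central projection $e$ of $\cB$ write $e\cM e=\cB e\otimes\cN_e$, where $\cN_e$ is a full factor. Apply Lemma \ref{split} i) in each $\cN_e$ to the matrix coefficients of $exe$. This gives a partition $\cZ(\cB)\subseteq\cA\subseteq\cB'\cap\cM$ with $\|\Pi_\cA x-E_\cB(x)\|_2<\eps/2$. Every refinement $\tilde\cB$ of $\cB\vee\cA$ commutes with $\cA$, and therefore satisfies
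\[\gamma_{\tilde\cB}(x-E_{\tilde\cB}(x))<\eps/2+\sum_{p\neq q}\gamma_{\tilde\cB}(pxq),\]
the sum being over atoms of $\cA$. We can treat these finitely many terms one after the other. So it suffices to prove the following: \emph{if $p,q$ are orthogonal central projections of a finite dimensional $\cB$, $y\in p\cM q$ and $\eps>0$, then some refinement $\tilde\cB$ has $\gamma_{\tilde\cB}(y)\leq2\eps$.}
\vskip 0.04in
\noindent We claim that if $\gamma_\cB(y)>\eps$ and $\delta>0$, then there are a refinement $\cB_1$ and $y'\in p\cM q$ with
\begin{equation}\label{step}\gamma_{\cB_1}(y')^2\leq\delta\|y\|^2,\qquad\|y-y'\|_2^2<\|y\|_2^2-\eps^2.\end{equation}
Let $m=m_1$ be given by Proposition \ref{pair} for $\delta$. Pick a Haar unitary $v\in\cB'\cap\cM^\omega$ with $\|E_v(y)\|_2>\eps$. By Lyapunov's convexity theorem, $\{v\}''$ contains a partition with $m$ atoms $z$ such that $\tau(ze)=\tau(e)/m$ for all minimal central projections $e$ of $\cB$. Lifting it gives a partition $\cD\subseteq\cB'\cap\cM$ with the same property for which $y'=\Pi_\cD y$ has $\|y'\|_2>\eps$. This gives the second inequality in (\ref{step}).
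\vskip 0.04in
\noindent For each $e\leq q$ let $\cG_e\subseteq\cN_e$ be the partition associated with $\cD e$ by Proposition \ref{pair} i). Let $\cB_1$ be generated by $\cB$, $\cD p$ and these $\cG_e$. Take a Haar unitary $u\in\cB_1'\cap\cM^\omega$. Since $u$ commutes with $\cD p$ and $y'$ commutes with $\cD$, the element $y'^*u^ky'\in q\cM^\omega q$ commutes with $\cD$. Hence
\[|\tau(y'^*u^ky'u^{-k})|\leq\|y\|^2\,\|\Pi_\cD(u^kq)\|_2.\]
For $e\leq q$ the contraction $u^ke$ lies in $(\cG_e'\cap\cN_e)^\omega$, and $\tau(u^ke)\to0$. So $\limsup_k\|\Pi_\cD(u^kq)\|_2\leq\delta$. Averaging over $k$ gives $\|E_u(y')\|_2^2\leq\delta\|y\|^2$, which proves the claim.
\vskip 0.04in
\noindent Now start from $y_0=y$ and $\cB_0=\cB$. As long as $\gamma_{\cB_j}(y_j)>\eps$, use the claim to obtain $\cB_{j+1}$ and $y_j'$ with $\gamma_{\cB_{j+1}}(y'_j)\leq2^{-j-1}\eps$, and put $y_{j+1}=y_j-y_j'$. Each step lowers $\|y_j\|_2^2$ by more than $\eps^2$, so the process stops at some index $N$. As $y=y_N+\sum_{j<N}y_j'$, we obtain $\gamma_{\cB_N}(y)\leq2\eps$.\end{proof}

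\begin{thm}\label{fullthm} Let $\cM$ be a separable full II$_1$ factor and $\cQ_0$ a separable diffuse amenable tracial von Neumann algebra. Give the set of trace preserving embeddings $\theta:\cQ_0\to\cM$ the Polish topology of pointwise $\|\cdot\|_2$-convergence. For a comeager set of $\theta$, the algebra $\cQ=\theta(\cQ_0)$ satisfies $\cQ'\cap\cM\subseteq\cQ$ and has the following property. For every subalgebra $\cQ\subseteq\cP\subseteq\cM$ there is a finite or countable partition of unity $z_0,z_1,\dots$ in $\cZ(\cP)$ such that $\cP z_0=\cQ z_0$ and
\[(\cP z_n)'\cap z_n\cM^\omega z_n=\mathbb Cz_n\quad\text{for all }n\geq1.\]
\end{thm}
\begin{proof} For $x\in\cM$ and $\eps>0$, let $U(x,\eps)$ be the set of $\theta$ whose range contains a finite dimensional $\cB$ with $\gamma_\cB(x-E_\cB(x))<\eps$. This set is open. Indeed, nearby embeddings of a finite dimensional algebra are conjugate by a unitary that is $\|\cdot\|_2$-close to $1$, and such a conjugation changes the quantity above by little.
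\vskip 0.04in
\noindent To see that $U(x,\eps)$ is dense, fix $\theta$ and a finite dimensional $\cB\subseteq\theta(\cQ_0)$. Let $\tilde\cB=\cB\vee\cA$ be given by Proposition \ref{kill}, with $\cZ(\cB)\subseteq\cA$. The algebra $\cB'\cap\theta(\cQ_0)$ is diffuse. So for each minimal central projection $e$ of $\cB$ it contains a partition of $e$ with the same traces as $\cA e$. Hence there is a unitary $v\in\cB'\cap\cM$ with $\tilde\cB\subseteq v\theta(\cQ_0)v^*$. The embedding $\Ad v\circ\theta$ lies in $U(x,\eps)$ and agrees with $\theta$ on $\theta^{-1}(\cB)$. Since $\cQ_0$ is hyperfinite \cite{Co76}, density follows.
\vskip 0.04in
\noindent Take $\theta$ in all the sets $U(x_j,1/k)$, where $(x_j)$ is $\|\cdot\|_2$-dense in $\cM$. Then $\inf_{\cB\subseteq\cQ}\gamma_\cB(x)=0$ for every $x\in\cM\ominus\cQ$. In particular:
\begin{itemize}
\item[$(*)$] If $x\in\cM\ominus\cQ$ commutes with a Haar unitary of $\cB'\cap\cM^\omega$ for every finite dimensional $\cB\subseteq\cQ$, then $x=0$.
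\end{itemize}
If $x=x^*\in\cQ'\cap\cM$, then $x-E_\cQ(x)$ lies in a masa of $\cB'\cap\cM$ for each such $\cB$, so it vanishes by $(*)$. Thus $\cQ'\cap\cM\subseteq\cQ$.
\vskip 0.04in
\noindent Now let $\cQ\subseteq\cP\subseteq\cM$. Then $\cP'\cap\cM=\cZ(\cP)\subseteq\cQ$. Let $z_0$ be the projection from Theorem \ref{known} iv), and let $x\in\cP z_0\ominus\cQ z_0$. Given $\cB$, add a Haar unitary of $(\cP'\cap\cM^\omega)z_0$ to one of $(1-z_0)(\cB'\cap\cM)(1-z_0)$. The sum is a Haar unitary commuting with $\cB$ and $x$, so $x=0$ by $(*)$. Hence $\cP z_0=\cQ z_0$. Finally, $(\cP'\cap\cM^\omega)(1-z_0)=\cZ(\cP)(1-z_0)$ is atomic, and we let $z_1,z_2,\dots$ be its minimal projections.\end{proof}

\vskip 0.04in
\noindent{\large\bf Factors with property Gamma}. Here we will make every expectation $E_\cP$ act as a Schur multiplier, while keeping the densities $\phi_\cA(x)$ under control. The next lemma does this on one block.

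\begin{lem}\label{block} Let $\cM$ be a separable II$_1$ factor with property Gamma. Let $\cA$ be a partition, $p\in\cA$ a projection, $e\leq1-p$ an atom, and $\eps>0$. Let $F\subset\cM$ be a finite set with $pxp=exe=0$ for all $x\in F$. There is a partition $\cA_1$, obtained by splitting each atom under $p+e$ into pieces of equal trace, such that:
\begin{enumerate}[i)]
\item $\|\phi_{\cA_1}(x)-\phi_\cA(x)\|_1\leq\eps$ for all $x\in F$;
\item for every subalgebra $\cP\supseteq\cA_1$ there is a contraction $h\in\cA_1p$ with $\big|\|E_\cP(pxe)\|_2^2-\langle hxe,x\rangle\big|\leq\eps$ for all $x\in F$.
\end{enumerate}
\end{lem}
\begin{proof} We may assume that $F$ consists of contractions. Split the atoms under $p$ finely, using Lemma \ref{split} for $F\cup\{xex^*:x\in F\}$. This changes the densities by at most $\eps/2$. It allows us to assume that the atoms $f\leq p$ of $\cA$ satisfy $\tau(f)\leq\tau(e)$ and
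\begin{equation}\label{scalar}\sum_{f\leq p}\Big\|fxex^*f-\frac{\|fxe\|_2^2}{\tau(f)}f\Big\|_1\leq\frac\eps4\qquad(x\in F).\end{equation}
Choose partial isometries $v_f$ with $v_fv_f^*=f$ and $v_f^*v_f\leq e$. Put $w_{f,x}=ex^*v_f\in e\cM e$, and let $n$ be the number of pairs $(f,x)$. Let $m=m_2$ be given by Proposition \ref{pair} for the constant $\eps/(4n^{3/2})$.
\vskip 0.04in
\noindent Lift a uniform partition of $\cM'\cap\cM^\omega$ with $m$ atoms to a sequence of partitions $\cD\subseteq\cA'\cap\cM$, each of which splits every atom of $\cA$ into $m$ pieces of equal trace. For every $a\in\cM$, the atoms $z$ of $\cD$ satisfy $\|[z,a]\|_2\to0$ and $\tau(za)\to\tau(a)/m$ along $\omega$. Below, $\approx$ means equality up to an error that tends to $0$ along $\omega$, uniformly in all the remaining choices. Apply Proposition \ref{pair} ii) in $e\cM e$ to $\cD e$ and the contractions $\Pi_\cD w_{f,x}$. This gives a partition $\cG$ of $e$, whose atoms $g$ satisfy $zgz=ze/m$. Set
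\[\cA_1=(\cA\vee\cD)p\oplus\cG\oplus\cA(1-p-e).\]

\noindent Let $f\leq p$ and $f'\leq1-p-e$ be atoms of $\cA$. For $x\in F\cup F^*$ we have
\begin{align*}
\|zfxg\|_2^2&\approx\tau(gz\,ex^*fxe\,z)\approx m^{-2}\|fxe\|_2^2,\\
\|zfxf'\|_2^2&\approx m^{-1}\|fxf'\|_2^2,\\
\|gxf'\|_2^2&\approx\tau(\Pi_\cD(g)\,xf'x^*)=m^{-1}\|exf'\|_2^2.
\end{align*}
The blocks under $p\times p$ and $e\times e$ vanish, and the remaining blocks are unchanged. Thus i) holds for $\omega$-almost all terms of the sequence.
\vskip 0.04in
\noindent For ii), let $\xi=e_\cP$ and $\eta=\Pi_\cD(e\xi)$. The vector $f\xi$ is $\cD$-central, because $\cD f\subseteq\cP$. Hence
\[\|E_\cP(fxe)\|_2^2=\langle\Pi_\cD(fxe\,\xi\,ex^*f),\xi\rangle\approx\langle fx\eta x^*f,\xi\rangle.\]
The vector $e\xi$ is $\cG$-central, and it is subtracial for $e\cM e$ once the inner product is divided by $\tau(e)$. By the choice of $\cG$, we get $\|[w_{f,x},\eta]\|\leq\eps/(4n)$ up to an error tending to $0$. Moreover
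\[fx\eta x^*f=fx\,\eta w_{f,x}\,v_f^*,\qquad fx\,w_{f,x}\eta\,v_f^*=fxex^*f\cdot v_f\eta v_f^*.\]
The vectors $v_f\eta v_f^*$ and $\xi$ are subtracial, so $h_f=\langle v_f\eta v_f^*,\xi\rangle/\tau(f)$ has modulus at most one. Summing over $f$ and using (\ref{scalar}), we see that $\|E_\cP(pxe)\|_2^2$ differs from $\sum_fh_f\|fxe\|_2^2$ by at most $\eps/2$, up to an error tending to $0$. So $h=\sum_fh_ff$ works.\end{proof}

\begin{thm}\label{gammathm} Every separable II$_1$ factor $\cM$ with property Gamma has a masa $\cA$ such that every subalgebra $\cA\subseteq\cP\subseteq\cM$ has the form
\[\cP=\cA z_0\oplus\bigoplus_{n\geq1}z_n\cM z_n\]
for a finite or countable partition of unity $z_0,z_1,\dots$ in $\cA$.\end{thm}
\begin{proof} Let $(x_j)$ be $\|\cdot\|_2$-dense in the unit ball of $\cM$. Starting from $\mathbb C1$, we apply Lemmas \ref{split} and \ref{block} infinitely many times. The $s$-th application is made with $\eps=2^{-s}k^{-2}$, where $k$ is the number of atoms at that moment. All atoms will have rational trace. The applications are grouped in rounds. Round $n$ produces a uniform partition $\cA_n$ with $k_n$ atoms, and a finite set $F_n$ annihilated by $\Pi_{\cA_n}$. We put $F_0=\emptyset$.
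\vskip 0.04in
\noindent Round $n$ begins by applying Lemma \ref{split} to $F_{n-1}\cup\{x_1,\dots,x_n\}$ and to each current atom. We split each of them into more than $n$ pieces, so that the resulting partition $\cA_n$ is uniform. Choose matrix units $(v^n_{ef})$ indexed by its atoms, with $v^n_{ee}=e$, and put
\[F_n=F_{n-1}\cup\{x_j-\Pi_{\cA_n}x_j:j\leq n\}\cup\{v^n_{ef}:e\neq f\}.\]
Then go through the atoms $p$ of $\cA_n$ one by one. When the turn of $p$ comes, list the atoms $e\leq1-p$ of the current partition, and apply Lemma \ref{block} to $p$, $e$ and $F_n$ for each of them. Each $e$ is still an atom when it is used. The rectangles $p\otimes e$ occurring in the round are disjoint and cover the complement of $\sum_pp\otimes p$.
\vskip 0.04in
\noindent Let $\cA=\bigvee_n\cA_n=L^\infty(X)$. By Lemma \ref{split} i), $\|\Pi_{\cA_n}x_j-E_{\cA_n}(x_j)\|_2\to0$ for all $j$, so $\cA$ is a masa. It follows that the scalar multiples of the elements of $\bigcup_nF_n$ are dense in $\cH=L^2(\cM)\ominus L^2(\cA)$. For $x\in F_n$, the successive densities of $x$ converge in $L^1(X\times X)$ to a function $\phi(x)$, and
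\begin{equation}\label{flat}\|\phi(x)-\phi_{\cA_n}(x)\|_1\leq k_n^{-2}.\end{equation}
Therefore the left and right actions of $\cA$ on $\cH$ extend to a normal representation $\pi$ of $L^\infty(X\times X)$, with $\langle\pi(K)x,x\rangle=\int K\phi(x)$ for these $x$.
\vskip 0.04in
\noindent Fix $\cA\subseteq\cP\subseteq\cM$. Add up the functions $h\otimes e$ that Lemma \ref{block} ii) provides in round $n$. We get a contraction $K^{(n)}\in L^\infty(X\times X)$ with
\[\big|\|E_\cP(x)\|_2^2-\langle\pi(K^{(n)})x,x\rangle\big|\leq k_n^{-2}\qquad(x\in F_n).\]
Let $K$ be a weak$^*$ cluster point of this sequence. Then $e_\cP$ and $\pi(K)$ have the same quadratic form on $\cH$, so they coincide there. Since $e_\cP$ is a projection,
\begin{equation}\label{schur}e_\cP|_\cH=\pi(1_S),\qquad\text{where }S=\{K=1\}.\end{equation}

\noindent It remains to identify $S$. Fix an atom $o$ of $\cA_n$ and consider the unit vectors $\zeta^n_f=k_n^{1/2}v^n_{of}e_\cP v^n_{fo}$. Their Gram matrix is
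\[K_n(e,f)=\langle\zeta^n_f,\zeta^n_e\rangle=k_n\|E_\cP(v^n_{ef})\|_2^2,\]
which we regard as a step function on $X\times X$. For $e\neq f$ we have $\phi_{\cA_n}(v^n_{ef})=k_n\,e\otimes f$. So (\ref{flat}) shows that $K_n(e,f)$ is within $1/k_n$ of the mean of $K$ over $e\otimes f$. By martingale convergence, $K_n\to K$ almost everywhere along a subsequence. The function $(2-2K_n)^{1/2}$ is a pseudometric. It follows that $S$ is symmetric up to a null set, and that for almost every triple $(s,t,t')$ the relations $(s,t)\in S$ and $(t,t')\in S$ imply $(s,t')\in S$.
\vskip 0.04in
\noindent By Fubini's theorem, the sections of $S$ satisfy $S_s=S_t$ modulo null sets for almost every $(s,t)\in S$. Let $X_1,X_2,\dots$ be the level sets of positive measure of the map $t\mapsto1_{S_t}\in L^1(X)$. Then $S\subseteq\bigcup_nX_n\times X_n$ modulo null sets. On $X_n$ the section is a fixed subset of $X_n$, which by symmetry is either null or all of $X_n$. Discarding the sets of the first kind, we get $S=\bigcup_nX_n\times X_n$. Put $z_n=1_{X_n}$ and $z_0=1-\sum_{n\geq1}z_n$. Then (\ref{schur}) reads $L^2(\cP)=L^2(\cA)\oplus\bigoplus_{n\geq1}z_n\cH z_n$, which is the assertion.\end{proof}

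\noindent Combining the two cases answers the question from the introduction.

\begin{thm}\label{main} Every separable II$_1$ factor $\cM$ contains a masa $\cA$ with the following property. For every subalgebra $\cA\subseteq\cP\subseteq\cM$ there is a finite or countable partition of unity $z_0,z_1,\dots$ in $\cZ(\cP)$ such that $\cP z_0=\cA z_0$ and, for $n\geq1$, $\cP z_n$ is a II$_1$ factor with
\[(\cP z_n)'\cap z_n\cM^\omega z_n=(\cM'\cap\cM^\omega)z_n.\]
In particular, $\cP'\cap\cM^\omega=\cM'\cap\cM^\omega$ whenever $\cP$ is a factor. If $\cM$ has property Gamma, then $\cP z_n=z_n\cM z_n$ for $n\geq1$.\end{thm}
\begin{proof} If $\cM$ is full, then $\cM'\cap\cM^\omega=\mathbb C$, and we apply Theorem \ref{fullthm} to $\cQ_0=L^\infty([0,1])$. Otherwise we apply Theorem \ref{gammathm}, together with the standard identity $(z\cM z)'\cap z\cM^\omega z=(\cM'\cap\cM^\omega)z$ for projections $z\in\cM$.\end{proof}

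\begin{cor}\label{cor} Let $\cM$ be a separable II$_1$ factor.
\begin{enumerate}[i)]
\item If $\cM$ is full, every separable diffuse amenable tracial algebra embeds in $\cM$ as a maximal element among the subalgebras $\cP$ with $\cP'\cap\cP^\omega$ diffuse.
\item If $\cM$ has property Gamma, some self-adjoint element of $\cM$ lies in no proper subfactor.
\item If $\cM$ is not amenable, it has a maximal amenable masa.
\item $\cM$ is hyperfinite (respectively McDuff, respectively Gamma) if and only if each of its self-adjoint elements lies in a II$_1$ subfactor with the same property.
\end{enumerate}
\end{cor}
\begin{proof} In Theorem \ref{fullthm} the summands $\cP z_n$, $n\geq1$, are full factors, which gives i). For ii), take a self-adjoint generator $a$ of the masa $\cA$ from Theorem \ref{main}. For iii), each summand $\cP z_n$ with $n\geq1$ is either full or a corner of $\cM$, so it is not amenable. For iv), suppose that a subfactor $\cP$ containing $a$ has one of the three properties. Then $\cP$ has property Gamma, and so does $\cM$, because $\cP'\cap\cP^\omega\subseteq\cM'\cap\cM^\omega$. Hence $\cP=\cM$. The converse is trivial.\end{proof}

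\begin{remark} Separability cannot be dropped. In $\cM^\omega$, self-adjoint elements with the same distribution are unitarily conjugate, so each of them lies in a hyperfinite subfactor. But $\cM^\omega$ is full whenever $\cM$ is.\end{remark}

\end{document}
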